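\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}
\def\pf{\noindent{\bf Proof: \,}}

\begin{document}

\title[Diagonal cosets at admissible and non-admissible levels]{Rationality and $C_2$-cofiniteness of diagonal coset vertex operator algebras at admissible and non-admissible levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

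\begin{abstract}
We prove that the diagonal coset of $L_{\g}(k,0)\otimes L_{\g}(l,0)$ is rational and $C_2$-cofinite for every simple Lie algebra $\g$, every admissible number $k$ and every positive integer $l$. Up to interchanging $k$ and $l$, and with at most finitely many exceptions for each $\g$, no other pair of nonzero non-critical levels has this property. Our proof of $C_2$-cofiniteness uses neither simplicity of the diagonal affine subalgebra nor complete reducibility of its modules. At certain non-admissible levels it yields infinite families of simple diagonal cosets which are $C_2$-cofinite and not rational.
\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a simple complex Lie algebra with Coxeter number $h_\g$ and dual Coxeter number $h^\vee$, and let $L_\g(k,0)$ be its simple affine vertex operator algebra of level $k\neq-h^\vee$. In $L_\g(k,0)\otimes L_\g(l,0)$ the diagonal currents generate an affine subalgebra $U_\g(k,l)$ of level $k+l$. Its commutant
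$$C_\g(k,l)=C(U_\g(k,l),L_\g(k,0)\otimes L_\g(l,0))$$
is the diagonal coset. When $k$ is admissible and $l$ is a positive integer, $U_\g(k,l)=L_\g(k+l,0)$ \cite{KW,KW1}. At other levels $U_\g(k,l)$ need not be simple.

A well-known conjecture asserts that $C_\g(k,l)$ is rational and $C_2$-cofinite for admissible $k$ and positive integral $l$ \cite[Conjecture 7.2]{CL}. The known cases include $l=1$ with $\g$ simply laced \cite{ACL}, $l=2$ with $\g=sl_2$ \cite{A,CFL} or $\g=E_8$ \cite{CL,Lin0}, and $k=-\frac12$ with $\g=sp_{2n}$ \cite{CL}. Lin \cite{Lin} added $l=2$ with $\g=so(2n)$ and $l=4$ with $\g=sl_2$. As for general results, McRae \cite{M2} proved that the coset of a strongly regular subalgebra in a strongly regular vertex operator algebra is rational once it is $C_2$-cofinite. Riesen \cite{R} proved $C_2$-cofiniteness of finite orbifolds, and Dong, Jiao and Xu \cite{DJX} gave a criterion for unitary algebras. At a non-integral admissible level, however, the affine algebra is not rational, $C_2$-cofinite or unitary.

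In this paper we prove the conjecture in full (see Theorem \ref{main}), and we go beyond admissible levels. We show that, for a positive integer $l$ and $k+l\ne-h^\vee$, the coset $C_\g(k,l)$ is $C_2$-cofinite whenever $U_\g(k,l)$ is quasi-lisse, and is rational if in addition $U_\g(k,l)$ is simple (see Theorem \ref{diagonal}). For instance, if
$$\g=D_4,E_6,E_7,E_8,\qquad k\in\Z,\qquad -h^\vee/6-1\le k\le-1,$$
then $C_\g(k,l)$ is $C_2$-cofinite for all $l\ge1$, and it is not rational for $l\ge-k$ (see Corollary \ref{deligne}).

We also show that the range of the conjecture is essentially optimal. Outside an explicit finite set of pairs, which is empty for $sl_2$, the coset $C_\g(k,l)$ with $k,l\in\C\setminus\{0,-h^\vee\}$ is rational and $C_2$-cofinite if and only if one level is a positive integer and the other is admissible (see Theorem \ref{range}). Remark \ref{open} says what is left undecided.

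The proof of $C_2$-cofiniteness is analytic. A linear form on the weight $n$ part of the coset is controlled by its correlation functions at $r\approx(\log n)^2$ points on a circle, with insertions of total weight $O(n/r)$. We place auxiliary fields between these points and rewrite the correlation functions so that each point, together with some auxiliary fields, fuses into the coset. If the form vanishes on $C_2$, the new functions have a zero of order $n$, and the three circles theorem forces the form to be zero for large $n$.

The rewriting uses linear dependence among permutation braids, an idea of Etingof and Penneys \cite{EP}. Bounding the weights of correlation functions modulo $C_2$ is also the starting point of \cite{R}, and our treatment of monomials is a quantitative version of arguments in \cite{GN,L2}. Rationality is deduced from $C_2$-cofiniteness by the strategy of McRae \cite{M1,M2}.

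Section 2 collects facts on affine vertex operator algebras and estimates their conformal blocks. Section 3 contains the main estimate. In Section 4 we prove general theorems on $C_2$-cofiniteness and rationality of cosets, and in Section 5 we apply them to diagonal cosets. Section 6 treats the converse.

\section{Preliminaries}

We write $Y(a,z)=\sum a_iz^{-i-1}$, $R_V=V/C_2(V)$, and $X_V$ for the variety of $R_V$. The \emph{total coefficient} of a linear combination is the sum of the absolute values of its coefficients. Constants implied by $O(\cdot)$ depend only on the algebras and on finitely many choices made once and for all.

\subsection{Affine vertex operator algebras}
Let $U$ be a nonzero quotient of the vacuum module $V_\g(k,0)$, where $\kappa=k+h^\vee\ne0$. Let $\{J^\alpha\}$ be an orthonormal basis of $\g$ and $\Omega=\sum_\alpha J^\alpha_0J^\alpha_0$. The Sugawara construction gives
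\begin{equation}\label{sug}
\kappa L(0)=\tfrac12\Omega+\sum_{j\ge1,\alpha}J^\alpha_{-j}J^\alpha_j,\qquad
\kappa L(-1)=\sum_{j\ge0,\alpha}J^\alpha_{-j-1}J^\alpha_j.
\end{equation}
The variety $X_U$ is a closed invariant cone in $\g^*\cong\g$, and $U$ is \emph{quasi-lisse} if $X_U$ consists of nilpotent elements \cite{AK}. In that case $V_\g(k,0)$ has a singular vector of positive weight, so $\kappa\in\Q_{>0}$ by \eqref{sug}. For the classification of quasi-lisse $L_\g(k,0)$, which we do not use, see \cite{ADS}.

The number $k$ is \emph{admissible} if $\kappa\in\Q_{>0}$ and $k\Lambda_0+\hat\rho$ is regular and dominant for its integral root system. If $\kappa=p/q$ in lowest terms, this means $p\ge h^\vee$ when $q$ is prime to the lacing number, and $p\ge h_\g$ otherwise.

\begin{theorem}[\cite{KW,KW1,Ar1,Ar2}]\label{adm}
Let $k$ be admissible.\\
(i) The maximal ideal of $V_\g(k,0)$ is generated by a singular vector of weight $s_0\circ k\Lambda_0$, where $s_0$ is the simple reflection of the integral Weyl group which is not in the Weyl group of $\g$.\\
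(ii) For $l\in\Z_{>0}$, the $\hat\g$-module $L_\g(k,0)\otimes L_\g(l,0)$ is completely reducible.\\
(iii) $L_\g(k,0)$ is quasi-lisse, and its modules in category $\mathcal O$ are direct sums of admissible modules.
\end{theorem}

\subsection{Modules of quasi-lisse affine vertex operator algebras}
From now on $U$ is quasi-lisse, but not necessarily simple. Let $\cU$ be the category of grading-restricted generalized $U$-modules. For $M\in\cU$, let $M_h$ be the generalized $L(0)$-eigenspace of eigenvalue $h$.

\begin{lemma}\label{cat}
There are positive integers $h_*,Q,\nu$ and a module $P\in\cU$ such that the following hold for all $M\in\cU$.\\
(i) The weights of $M$ lie in $\frac1Q\Z_{\ge0}$. The module $M$ has finite length and is generated by $E(M)=\bigoplus_{h\le h_*}M_h$ under the modes $J^\alpha_{-j}$, $j\ge1$.\\
(ii) $\Hom(U,M)=M_0$. In particular $U$ is projective.\\
(iii) $P$ is generated by a vector $e\in E(P)$, and every vector of $E(M)$ is the image of $e$ under a homomorphism $P\to M$. The Jordan blocks of $L(0)$ on $M$ have size at most $\nu$.\\
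(iv) For $h>h_*$ the identity of $M_h$ equals $\sum_{1\le j\le h,\alpha}J^\alpha_{-j}Z^\alpha_{h,j}$. Here $Z^\alpha_{h,j}$ is independent of $M$, lowers weights by $j$, and is a combination, with total coefficient $h^{O(1)}$, of products of $O(1)$ modes $J^\beta_i$ with $|i|\le h$.
\end{lemma}
\pf The algebra $R_U^\g$ is finite dimensional, and $R_U$ maps equivariantly onto the associated graded of the Zhu algebra. So $q(\Omega/2\kappa)=0$ in the Zhu algebra for some monic polynomial $q$. By \cite{FZ}, there is a vector in the kernel of $V_\g(k,0)\to U$ whose zero mode is $q(\Omega/2\kappa)$ plus ordered products of modes beginning with a negative mode. These products have bounded length, and their coefficients grow polynomially in the indices. By \eqref{sug}, $q(L(0))$ therefore acts on every $M$ as a sum of products of modes beginning with a negative mode, with the same bounds. Choose an integer $h_*\ge2$ which exceeds the moduli of the roots of $q$ by at least $1$.

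An irreducible object of $\cU$ is $L_\g(k,\lambda)$ with $\lambda$ dominant integral. Its lowest weight $(\lambda,\lambda+2\rho)/2\kappa$ is a root of $q$, so only finitely many $\lambda$ occur. Together with the invertibility of $q(L(0))$ on $M_h$ for $h>h_*$, this gives (i). The positive modes kill $M_0$ and $\Omega$ is nilpotent on it, so $\g$ kills it too. This gives (ii).

Only finitely many irreducible $\g$-modules occur in the spaces $E(M)$, and products of positive modes of total degree greater than $h_*$ kill these spaces. Hence their common annihilator $\mathfrak a\subset U(\g[t])$ has finite codimension. The $\hat\g$-module induced from $U(\g[t])/\mathfrak a$ has a finite filtration by Weyl modules, so its largest quotient which is a $U$-module lies in $\cU$. Let $e$ be the part of weight $\le h_*$ of the image of $1$ in this quotient, and let $P$ be the submodule it generates. This pair has the stated mapping property. In particular every $M$ is a quotient of a sum of copies of $P$, which gives $\nu$.

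Finally, for $h>h_*$ the inverse of $q(L(0))$ on $M_h$ is a polynomial in $L(0)$ of degree less than $\nu$ with coefficients $h^{O(1)}$. This gives (iv).
\qed

\subsection{Conformal blocks}
By Lemma \ref{cat}, $\cU$ is the category of $C_1$-cofinite $U$-modules and is closed under contragredients. It is therefore a braided tensor category in the sense of \cite{HLZ}, with right exact tensor product $\bt$ \cite{CY,H}. We suppress the associativity and unit isomorphisms.

A \emph{configuration} is a point of the universal cover of $\{z\in\C^p\mid z_a\ne z_b\}$, based at the real chamber $z_1>\dots>z_p$. A morphism $\beta:M^1\bt\cdots\bt M^p\to M$ defines a map
$$\Psi_\beta(z):M^1\otimes\cdots\otimes M^p\to\textstyle\prod_hM_h,$$
holomorphic in the configuration $z$. It is the analytic continuation of $\beta$ applied to the product $\mathcal Y(v_1,z_1)\cdots\mathcal Y(v_p,z_p)\1$ of the universal intertwining operators. We use the following standard properties.

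(P1) $\Psi_\beta$ is natural in all the modules, is covariant under translations and dilations, and has the $L(-1)$-derivative property. A factor $U$ carrying $\1$ may be omitted. For each $z$, the map $\beta\mapsto\Psi_\beta(z)$ is injective.

(P2) Divide the factors into $r$ consecutive groups. Given a configuration $c$ of $r$ points and configurations $\zeta^1,\dots,\zeta^r$ for the groups, let $c+t\zeta$ consist of the points $c_j+t\zeta^j_a$. If $\beta=\beta'\circ(\beta_1\bt\cdots\bt\beta_r)$, then for small $t$
$$\Psi_\beta(c+t\zeta)=\Psi_{\beta'}(c)\circ\big(\Psi_{\beta_1}(t\zeta^1)\otimes\cdots\otimes\Psi_{\beta_r}(t\zeta^r)\big).$$
The matrix coefficients on the right are convergent series in $\C((t^{1/Q}))[\log t]$.

(P3) Composing $\beta$ with a braid amounts to continuing $\Psi_\beta$ along that braid and permuting the arguments.

We call a morphism $U\to M^1\bt\cdots\bt M^p$ a \emph{section}, and a linear form $\beta$ on the space of sections a \emph{block}. By Lemma \ref{cat}(ii), a block is a form on the weight zero space, so it defines a scalar function $\Psi_\beta=\beta\circ\Psi_{\rm id}$. For $J\in\g$ and $j\ge1$ this function satisfies
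\begin{equation}\label{wardU}
\Psi_\beta(\dots,J_{-j}v_a,\dots)=-\sum_{b\ne a}\sum_{i\ge0}\binom{-j}{i}(z_b-z_a)^{-j-i}\,\Psi_\beta(\dots,J_iv_b,\dots).
\end{equation}
Fix a norm on each $E(M)$, with $\|e\|\le1$. Let $\|\beta\|_z$ be the maximum of $|\Psi_\beta(z)(v_1,\dots,v_p)|$ over $v_a$ in the unit ball of $E(M^a)$.

For $r\ge8$ put $c_j=e^{2\pi\sqrt{-1}j/r}$, and from now on let $c=(c_1,\dots,c_r)$. Let $\Gamma$ be the polygonal arc with vertices $c_1,\dots,c_r$. By bending the real line onto $\Gamma$, we regard points lying in order on $\Gamma$ as a configuration, and call it \emph{ordered}. Given a constant $K$, call a configuration \emph{tame} if
$$p\le Kr,\qquad |z_a|\le1+K/r,\qquad |z_a-z_b|\ge r^{-K}.$$
A path of tame configurations is \emph{tame} if each point travels a distance at most $K$. We enlarge $K$ when necessary, always independently of $r$. The notation $x\preceq y$ means $x\le\exp(r^{O(1)})\,y$.

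\begin{lemma}\label{compare}
Let $\beta$ be a block on modules taken from a fixed finite set.\\
(i) If $z$ and $z'$ are joined by a tame path, then $\|\beta\|_{z'}\preceq\|\beta\|_z$.\\
(ii) Let $z$ be tame and ordered. Let $\|\beta\|'$ be the norm of $\beta$ when the point $z_a$ is deleted and $M^a\bt M^{a+1}$ is placed at $z_{a+1}$. Then $\|\beta\|'\preceq\|\beta\|_z\preceq\|\beta\|'$.
\end{lemma}
\pf By \eqref{sug} and \eqref{wardU}, the restriction of $\Psi_\beta$ to the spaces $E(M^a)$ satisfies the Knizhnik--Zamolodchikov equations
$$\kappa\,\partial_{z_a}\Psi_\beta=-\sum_{b\ne a}\sum_{i,j\ge0,\alpha}\binom{-1-j}{i}\frac{\Psi_\beta(\dots,J^\alpha_jv_a,\dots,J^\alpha_iv_b,\dots)}{(z_b-z_a)^{1+i+j}}.$$
Their coefficients have norm $r^{O(1)}$ at tame configurations, so Gronwall's inequality gives (i). Note also that, by \eqref{wardU}, putting fixed vectors outside $E(M^a)$ in one or two arguments costs only a factor $r^{O(1)}$.

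For (ii), move $z_a$ along $\Gamma$ towards $z_{a+1}$ and put $x=z_a-z_{a+1}$. By (P2), $\Psi_\beta(\dots,v,v',\dots)$ is the fused function evaluated on $\mathcal Y(v,x)v'$. The coefficients of finitely many series $\mathcal Y(v,x)v'$ span $E(M^a\bt M^{a+1})$. The powers of $\log x$ in these series are bounded. Hence finite differences and Cauchy's formula recover each such coefficient from a bounded number of turns around a circle $|x|=r^{-O(1)}$. Together with (i), this gives $\|\beta\|'\preceq\|\beta\|_z$.

Conversely, let $\psi(x)$ be the form $x^{\wt v+\wt v'}\Psi_\beta(\dots,v,v',\dots)$ on the spaces $E(M^b)$. The equation above becomes
$$x\psi'=\Big(H_0+\sum_{i\ge1}H_ix^i\Big)\psi,\qquad \|H_0\|=O(1),\quad\|H_i\|\le r^{O(i)}.$$
Write $\psi=\sum_h\psi_h(\log x)x^h$, where $h\in\frac1Q\Z_{\ge0}$ and the polynomials $\psi_h$ have bounded degree. Then $(h+\partial-H_0)\psi_h=\sum_{i\ge1}H_i\psi_{h-i}$, and $h+\partial-H_0$ has an inverse of norm at most $1$ once $h$ exceeds a constant. The remaining $\psi_h$ are values of the fused function on fixed vectors of $M^a\bt M^{a+1}$. Hence $\|\psi_h\|\le r^{O(h+1)}\|\beta\|'$ for all $h$. Summing the series at a sufficiently small $|x|=r^{-O(1)}$ and applying (i), we get $\|\beta\|_z\preceq\|\beta\|'$.
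\qed

\vskip.2cm
Fix bases of $\Hom(U,P)$ and $\Hom(P,P\bt P)$. A \emph{chain} is a section
$$\sigma=(1\bt\alpha_{r-1})\circ\cdots\circ(1\bt\alpha_2)\circ\alpha_1\circ\alpha_0:U\to P^{\bt r},$$
where the $\alpha_j$ belong to these bases and each is applied to the last factor.

\begin{corollary}\label{two}
(i) A block $\beta$ on $r$ copies of $P$ satisfies $\|\beta\|_c\preceq\max_\sigma|\beta(\sigma)|$, where $\sigma$ runs over the chains.\\
(ii) If $\tau_1,\dots,\tau_r$ belong to a fixed finite set of sections and $z$ is tame and ordered, then every block satisfies $|\beta(\tau_1\bt\cdots\bt\tau_r)|\preceq\|\beta\|_z$.
\end{corollary}
\pf For (i), fuse the last two points, use $E(P\bt P)=\sum_\alpha\alpha(E(P))$, and repeat. For (ii), fuse the points belonging to each $\tau_j$ and evaluate on the vectors $\tau_j(\1)$. Each argument uses Lemma \ref{compare} only $O(r)$ times.
\qed

\section{Correlation functions of coset vertex operator algebras}

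In this section and the next, $A$ is a simple vertex operator algebra of CFT type with $L(1)A_1=0$. We assume that $\g\subset A_1$ generates a quasi-lisse affine subalgebra $U$ of non-critical level, and we put $C=C(U,A)$.

\subsection{Operator product expansions}
We have $L(i)=L_U(i)+L_C(i)$ with two commuting Virasoro algebras \cite{FZ}, and we abbreviate $L_C(0)$ to $L_C$. The generalized eigenspaces $A^{[h]}$ of $L_C$ are objects of $\cU$. By Lemma \ref{cat}, they vanish unless $h\in\frac1Q\Z$ and $h\ge-h_*$, and $\Hom(U,A^{[h]})=C_h$. Let $\Pi_h$ be the projection of $A$ onto the generalized eigenspace of $L_U(0)$ of eigenvalue $h$. Then $C=\Pi_0A$.

The algebra $C$ is simple. Indeed, if $v\in C$ is nonzero and homogeneous, simplicity of $A$ and skew-symmetry give $\1=\sum_iv_ia^i$ with $a^i\in A$, and applying $\Pi_0$ we may take $a^i\in C$. Moreover $C$ is of CFT type and $L_C(1)C_1=0$, so $C$ is self-dual \cite{L1}.

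Let $Y(u;z)\in\prod_wA_w$ be the rational function whose expansion is $Y(u_1,z_1)\cdots Y(u_p,z_p)\1$. For $a\in A$ and a rational function $F$ vanishing at infinity, put $a[F]={\rm Res}_xF(x)Y(a,x)$, with $F$ expanded in powers of $x^{-1}$. For $j\ge1$ the residue theorem gives
\begin{align}\label{ward}
a[(x-z_b)^{-j}]\,Y(u;z)&=Y(\dots,a_{-j}u_b,\dots;z)\\
&+\sum_{b'\ne b}\sum_{i\ge0}\binom{-j}{i}(z_{b'}-z_b)^{-j-i}\,Y(\dots,a_iu_{b'},\dots;z).\notag
\end{align}

Let $\phi$ be a linear form on $C$ which is supported in weight $n$ and vanishes on $C_2(C)$. Extend it to $A$ through $\Pi_0$, and put $\Phi(u;z)=\phi(Y(u;z))$. Since $\phi$ kills $J_{-j}A$ for $J\in\g$ and $j\ge1$, it kills the left side of \eqref{ward} when $a\in\g$.

\begin{lemma}\label{vanish}
If $v_1,\dots,v_p\in C$ are homogeneous and $\sum\wt v_a<n$, then $\Phi(v;z)=0$.
\end{lemma}
\pf We use induction on $p$, for all $n$ and $\phi$ at once. The case $p=0$ is clear. Apply \eqref{ward} with $a=v_1$, $b=j=1$ and $u=(\1,v_2,\dots,v_p)$. On $C$ we have $\phi\circ a[(x-z_1)^{-1}]=\phi\circ a_{-1}$, and this form has weight $n-\wt v_1$ and kills $C_2(C)$. By induction, both the left side and the double sum contribute zero.
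\qed

\vskip.2cm
A morphism $f:M\to A^{[h]}$ in $\cU$ will be called a \emph{field of weight $h$}.

\begin{lemma}\label{ope}
For fields $f_a$ on $M^a$ there are unique morphisms $\gamma^h(f;z):M^1\bt\cdots\bt M^p\to A^{[h]}$, holomorphic in $z$, such that $\Psi_{\gamma^h(f;z)}(z)(v_1,\dots,v_p)$ is the $A^{[h]}$-component of $Y(f_1v_1,\dots,f_pv_p;z)$. They satisfy
\begin{equation}\label{hom}
\gamma^h(t^{L_C}f;tz)=t^{L_C}\gamma^h(f;z).
\end{equation}
If the fields are divided into consecutive groups $f^1,\dots,f^m$ and $z$ is a configuration of $m$ points, then for small $t$
\begin{equation}\label{opeq}
\gamma^h(f;z+t\zeta)=\sum_{h_1,\dots,h_m}\gamma^h\big(\gamma^{h_1}(f^1;t\zeta^1),\dots,\gamma^{h_m}(f^m;t\zeta^m);z\big).
\end{equation}
\end{lemma}
\pf Once the morphisms exist, their uniqueness, holomorphy and \eqref{hom} follow from (P1). For $p=1$ and $z=0$ take $f_1$ itself. For $p=2$ and $z=(1,0)$, use the universal property of $\bt$. Translations and dilations then settle all cases with $p\le2$, because $L_C(-1)$ and $L_C$ are $U$-module maps.

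Suppose that the right side of \eqref{opeq} is defined. By \eqref{hom} and Lemma \ref{cat}(iii), it is a formal series $\tilde\gamma=\sum_iF_i(t)\beta_i$, where $\{\beta_i\}$ is a basis of the space of morphisms and $F_i\in\C((t^{1/Q}))[\log t]$. By (P2) and associativity in $A$, the series $\sum F_i(t)\Psi_{\beta_i}(z+t\zeta)$ is the expansion of the given component of $Y$. The $\Psi_{\beta_i}$ are linearly independent at every configuration, so Cramer's rule shows that the $F_i$ converge. Thus that component lies in the span of the $\Psi_{\beta_i}$ for small $t$, and by analytic continuation at every configuration. Grouping two adjacent fields proves existence by induction on $p$, and the same argument then proves \eqref{opeq}.
\qed

\subsection{An exchange relation}
Call a section $\tau:U\to M^1\bt\cdots\bt M^p$ \emph{null} if $\gamma^h(f;z)\circ\tau=0$ for all $f,z,h$. By (P3), braids preserve null sections. By \eqref{opeq}, a null section remains null when a morphism $M^a\to N^1\bt\cdots\bt N^i$ is applied to one factor. In particular it remains null when another section is inserted next to a factor. We write $\equiv$ for equality modulo null sections, and $\tau[y]$ for the result of inserting a section $y$ just before the last factor of $\tau$.

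\begin{lemma}\label{exchange}
There is a section $y:U\to P^{\bt s}$ with the following properties.\\
(i) There are fields $b=(b_1,\dots,b_s)$ on $P$ and real numbers $\frac14>\zeta_1>\dots>\zeta_s>-\frac14$ such that $\gamma^0(b;\zeta)y(\1)=\1$.\\
(ii) For $i\ge1$ and every section $\tau:U\to P^{\bt i}\bt P$ there is a finite sum
$$\tau[y]\equiv\sum(1\bt g\bt1)\circ(\tau'\bt\tau'').$$
In each term, $g$ is a braid on the $s$ inserted factors, and $\tau':U\to P^{\bt i}\bt P^{\bt s'}$ and $\tau'':U\to P^{\bt(s-s')}\bt P$ for some $0\le s'\le s$.
\end{lemma}
\pf Call a braid \emph{layered} if its strands can be given distinct heights so that the higher strand passes over the lower at every crossing. Such a braid is determined by its permutation and the heights. It can therefore be written using any reduced word for its permutation, with suitable signs.

By right exactness, $P^{\bt m}$ is a quotient of $e^{O(m)}$ copies of $P$. Hence $\dim\End(P^{\bt m})<m!$ for large $m$, and the $m!$ layered braids whose heights are the initial positions act in a linearly dependent way, as in \cite{EP}. Precompose a relation among them with the inverse of one braid occurring in it. We obtain an element
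\begin{equation}\label{rel}
1+\sum_g\lambda_g\,g\qquad(g\text{ layered, with nontrivial permutation})
\end{equation}
which acts as zero on $P^{\bt m}$.

Let $\sigma$ belong to a fixed basis of $\Hom(U,P\bt P)$. Put $\sigma^{(0)}={\rm id}_U$ and $\sigma^{(m)}=\sigma[\sigma^{(m-1)}]$. Choose the least $m\ge1$ for which some element of the form \eqref{rel}, applied to the last $m$ factors of $\sigma^{(m)}$, gives a null section. The terms whose permutation fixes the last strand add up to $\sigma[y_\sigma]$. Here $y_\sigma$ is obtained from $\sigma^{(m-1)}$ by an element of the form \eqref{rel}, so it is not null. (If $m=1$, then $y_\sigma={\rm id}_U$.)

Every other $g$ has the form $g_1g_0^{\pm1}g_2$, where $g_0$ crosses the last two strands and $g_1,g_2$ do not involve the last strand. Put $y'=g_2\sigma^{(m-1)}$. By naturality of the braiding, $\sigma[y']$ is obtained from $\sigma\bt y'$ by moving the second strand to the last position, either over or under all the strands of $y'$. For one of these two choices, $g_0^{\pm1}$ cancels the last crossing. Thus $g\sigma^{(m)}$ is obtained from $\sigma\bt y'$ by a braid on the inner strands. This proves the relation in (ii) for $\sigma[y_\sigma]$.

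Let $y$ be the tensor product of all the $y_\sigma$. The relation holds for each $\sigma[y]$, since the other factors of $y$ can be absorbed into $\tau'$ and $\tau''$. As $U$ is projective and $P^{\bt i}$ is a quotient of a sum of copies of $P$, every $\tau$ is a sum of sections $(F\bt1)\sigma$ with $F:P\to P^{\bt i}$. This proves (ii).

Since $y_\sigma$ is not null, some vector $x=\gamma^h(f;z)y_\sigma(\1)\in C_h$ is nonzero. If $h>0$, simplicity of $C$ gives $v\in C$ and $j\ge0$ such that $v_jx$ is a nonzero multiple of $\1$. The commutator formula expresses $v_jx$ through vectors $\gamma^0(f';z)y_\sigma(\1)$, where $f'$ is obtained by replacing one $f_a$ by some $v_i\circ f_a$. So we may assume $x=\1$. By \eqref{hom} and \eqref{opeq}, it follows that $\gamma^0(b;\zeta)y(\1)$ is not identically zero for suitable fields $b$. It is then nonzero at a point of the real chamber, and rescaling gives (i).
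\qed

\subsection{The main estimate}

\begin{proposition}\label{cut}
There are constants $0<\theta<1$ and $K$, independent of $n$, $\phi$ and $r$, with the following property. Let $f_1,\dots,f_r$ be fields on $P$ of total weight $H\le n$. Let $\mathsf M$ be the supremum of $|\Phi|$ over tame configurations, when the arguments are $f_1,\dots,f_r$ and $r-1$ copies of each of $b_1,\dots,b_s$, each evaluated on a vector in the unit ball of $E(P)$. Then
$$|\Phi(f_1e,\dots,f_re;c)|\preceq\theta^{\,n-H}\,\mathsf M.$$
\end{proposition}
\pf For a list $F$ of fields, let $\beta(F;z)$ be the block $\tau\mapsto\phi(\gamma^n(F;z)\tau(\1))$. The value at $z$ of its function $\Psi$ is the correlation function $\Phi$. By Corollary \ref{two}(i), it suffices to estimate $\beta(f;c)(\sigma)$ for a chain $\sigma$.

\emph{Step 1: cutting the chain.} Let $\tilde\sigma$ be obtained from $\sigma$ by inserting $y$ in each of the $r-1$ gaps between its factors. Apply Lemma \ref{exchange}(ii) to $\alpha_1\alpha_0$, then to each resulting $(1\bt\alpha_2)\tau''$, and so on. We may take every $\tau''$ from fixed bases, so that only finitely many instances of the lemma occur. This gives
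\begin{equation}\label{cutq}
\tilde\sigma\equiv\sum g_1\cdots g_{r-1}\circ(\tau_1\bt\cdots\bt\tau_r),
\end{equation}
with $e^{O(r)}$ terms, in which the $g_j$ and $\tau_j$ belong to fixed finite sets. The braid $g_j$ acts on the $s$ factors in the $j$th gap. The section $\tau_j$ involves the $j$th factor of $\sigma$, the first $s_j$ factors of the next gap, and the last $s-s_{j-1}$ factors of the previous gap. Call $(g_j,s_j)$ the \emph{type} of the $j$th gap.

Place the $j$th factor of $\sigma$ at $c_j$. Place the factors of the $j$th gap at points $c_j+\xi(c_{j+1}-c_j)$, where $\xi$ lies in the open square $\Delta$ with diagonal $[0,1]$. The squares belonging to different gaps are disjoint. Let $\mathcal M$ be the product, over all possible types, of the universal cover of the space of $s$ distinct points in $\Delta$. This is a connected complex manifold which does not depend on $r$.

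\emph{Step 2: estimating one term.} Fix a term of \eqref{cutq}. A point $\xi\in\mathcal M$ defines a configuration $z(\xi)$, each gap using the coordinates of its type. Let $F$ consist of the fields $f_j$ at the $c_j$ and of $b_1,\dots,b_s$, in any order, in each gap. Put
$$G(\xi)=\beta(F;z(\xi))(\tau_1\bt\cdots\bt\tau_r).$$
If $\xi$ stays in a fixed compact set, then $z(\xi)$ is joined to an ordered configuration by a tame path, and $\|\beta(F;z(\xi))\|_{z(\xi)}\le\mathsf M$. Lemma \ref{compare}(i) and Corollary \ref{two}(ii) give $|G|\preceq\mathsf M$ on that set.

Choose a small open set $\mathcal M_0\subset\mathcal M$ around an ordered point, such that the points of each $\tau_j$ stay within $|c_1-c_2|/10$ of $c_j$. For $\xi\in\mathcal M_0$ write $z(\xi)=c+\eta$, grouping the points according to the $\tau_j$. By \eqref{hom} and \eqref{opeq},
$$\beta(t^{L_C}F;c+t\eta)(\tau_1\bt\cdots\bt\tau_r)=\sum_{h_1,\dots,h_r}t^{h_1+\dots+h_r}\,\Phi(v_1^{h_1},\dots,v_r^{h_r};c),$$
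where $v^h_j=\gamma^h(F^j;\eta^j)\tau_j(\1)\in C_h$. No points collide for $0<|t|\le2$, so this function is holomorphic on $|t|\le2$. By Lemma \ref{vanish} it vanishes to order at least $n$ at $0$.

Since $L(0)$ is semisimple on $A$, a field $f'$ of weight $h$ satisfies $t^{L_C}f'=t^hf'\circ t^{-\mathsf N}$, where $\mathsf N$ is the nilpotent part of $L_U(0)$ on $P$. On $|t|=2$, the argument used above therefore bounds the function by $\exp(r^{O(1)})2^H\mathsf M$. The Schwarz lemma gives $|G|\preceq2^{H-n}\mathsf M$ on $\mathcal M_0$.

Now apply the three circles theorem along chains of balls. For each compact set $\mathcal K\subset\mathcal M$, it gives a compact set $\mathcal K'$ and $0<\epsilon<1$ such that $\sup_{\mathcal K}|G|\le(\sup_{\mathcal M_0}|G|)^\epsilon(\sup_{\mathcal K'}|G|)^{1-\epsilon}$ for all holomorphic $G$. With $\theta=2^{-\epsilon}$, we obtain
\begin{equation}\label{small}
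\sup\nolimits_{\mathcal K}|G|\preceq\theta^{\,n-H}\mathsf M .
\end{equation}

\emph{Step 3: removing the auxiliary fields.} Put $\rho_j=c_j-c_{j+1}$. In the $j$th gap place the fields $(t\rho_j)^{L_C}b_a$ at the points $\frac12(c_j+c_{j+1})+t\rho_j\zeta_a$, and evaluate the resulting block on $\tilde\sigma$. By \eqref{hom}, \eqref{opeq} and Lemma \ref{exchange}(i), we get a holomorphic function on $|t|\le1$ whose value at $0$ is $\beta(f;c)(\sigma)$.

Let $|t|=1$ and $0\le\arg t\le2\pi$. The operators $(t\rho_j)^{L_C}$ change the bound $\mathsf M$ only by a factor $r^{O(r)}$. By (P3), each term of \eqref{cutq} contributes a value of a function $G$ at the point whose coordinate of type $(g,s')$ is the configuration $\frac12-t\zeta$ moved by the braid $g$. These points form a compact set $\mathcal K$ independent of $r$. The maximum principle and \eqref{small} complete the proof.
\qed

\section{$C_2$-cofiniteness and rationality of coset vertex operator algebras}

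We keep the assumptions of Section 3, and suppose in addition that
\begin{equation}\label{fin}
\dim A/(C_2(A)+\g_{-1}A)<\infty .
\end{equation}

\subsection{Estimates for monomials}
By \eqref{fin}, $R_A$ is finitely generated. Hence $A$ is strongly generated by a finite set $S$ of homogeneous vectors of positive weight \cite{L2}. We include the $J^\alpha$ in $S$, and let $D$ be the largest weight in $S$. A \emph{monomial} is an expression $a^1_{-j_1}\cdots a^m_{-j_m}\1$ with $a^i\in S$ and $j_i\ge1$. Its \emph{length} is $\sum\wt a^i$, which is at most its weight. Let $\|\phi\|_d$ be the maximum of $|\phi|$ on the monomials of length at most $d$.

Throughout this subsection $n$ is large and $r=\lceil(\log n)^2\rceil$. In particular, the points of a tame configuration are at least $1/n$ apart. For $R=n^{K_0}$, let $B_d$ be the absolutely convex hull of the vectors $R^{d-d'}u$, where $u$ is a monomial of length $d'\le d$. Note that $RB_{d-1}\subset B_d$.

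\begin{lemma}\label{straight}
The constant $K_0$ can be chosen so that the following holds. Let $u$ be a monomial of length $d$, and let $a\in S$ satisfy $\wt u+\wt a\le n^2$. Then $a_iu\in RB_{d+\wt a-1}$ for $i\ge0$. Moreover, interchanging two adjacent factors changes $u$ by an element of $RB_{d-1}$.
\end{lemma}
\pf We use induction on $d+\wt a$. Commute $a_i$ to the right until it kills $\1$. In a commutator $[a_i,a'_{-j}]=\sum_{m\ge0}\binom im(a_ma')_{i-j-m}$, each $a_ma'$ is a fixed combination of monomials of length less than $\wt a+\wt a'$. On the factors to its right, the commutator therefore acts as a combination of normally ordered products of modes of generators whose weights add up to less than $\wt a+\wt a'$. Only indices of size $O(n^2)$ contribute, so the total coefficient is $n^{O(1)}$.

The nonnegative modes in these products act first, and the induction hypothesis applies to each of them. Thus $a_iu\in n^{O(1)}B_{d+\wt a-1}$, with an exponent independent of $K_0$, and we take $K_0$ larger than this exponent. The same computation with $[a_{-i},a'_{-j}]$ proves the second assertion.
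\qed

\vskip.2cm
We shall use the following counting principle. Suppose that some expressions are given nonnegative integral sizes, and that some of them are called terminal. Suppose that each expression is the sum of at most one terminal expression of the same size and a combination of smaller expressions, in which the terms smaller by $j$ have total coefficient $n^{O(j)}$. Then, by induction, an expression of size $m$ is a combination of terminal ones with total coefficient $n^{O(m)}$.

Fix a tame configuration $z$. A \emph{product} is an expression $Y(u_1,\dots,u_p;z)$ with monomials $u_b$. Its weight and length are the sums of those of the $u_b$. A \emph{word} is an expression
$$a^1[(x-z_{b_1})^{-j_1}]\cdots a^m[(x-z_{b_m})^{-j_m}]\1,\qquad a^i\in S,\ j_i\ge1.$$
Its weight and length are defined to be those of $a^1_{-j_1}\cdots a^m_{-j_m}\1$.

\begin{lemma}\label{words}
Let $W\le3n$. A product of weight at most $W$ and length at most $d$ is a combination of words satisfying the same bounds, with total coefficient $n^{O(W)}$. The same holds with products and words interchanged.
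\end{lemma}
\pf Consider products preceded by operators $a[(x-z_b)^{-j}]$, with size equal to total weight plus total length. Formula \eqref{ward} converts the innermost operator into a factor of $u_b$, or conversely, without changing the size. By Lemma \ref{straight}, its error terms have weight smaller by $j+i$ and length smaller by some $i'\ge1$, and those with given $i,i'$ have total coefficient $n^{O(j+i+i')}$. Convert all the factors in the desired direction and apply the counting principle.
\qed

\begin{lemma}\label{interpolate}
Let $d\le n$ and $W=d+n/r$. Then $\|\phi\|_d\le n^{O(W)}\max|\Phi(u_1,\dots,u_r;c)|$, where the maximum is over monomials of total weight at most $W$.
\end{lemma}
\pf We have $a_{-j}=a[x^{-j}]$. Write $j=qr-i$ with $q\ge1$ and $0\le i<r$. As series in $x^{-1}$,
$$x^{-j}=\sum_{m\ge q}\binom{-q}{m-q}\frac{x^i}{(x^r-1)^m}.$$
The $m$th term is a combination of the functions $(x-c_b)^{-m'}$, $1\le m'\le m$. Its total coefficient is at most $re^{O(m)}$, by Cauchy's formula on circles of radius $1/(2r)$ about the $c_b$. The corresponding operator raises weights by at least $(m-1)r$.

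Substitute this expansion for every factor of a monomial of weight $n$ and length at most $d$. Only terms with $\sum(m-1)\le n/r$ contribute to weight $n$. They are combinations of words of weight at most $W$, with total coefficient $n^{O(W)}$. Now apply Lemma \ref{words}.
\qed

\begin{lemma}\label{reduce}
If $z$ is tame and $u_1,\dots,u_p$ are monomials of total weight at most $W\le3n$, then
$$|\Phi(u;z)|\le n^{O(W)}e^{O(n/r)}\,\|\phi\|_{d},\qquad d=\tfrac{D}{D+1}W+O(r).$$
\end{lemma}
\pf Choose $w_0\ge1$ such that $A_w\subset C_2(A)+\g_{-1}A$ for $w\ge w_0$. Suppose that the factors $a_{-1}$ of some $u_b$ have total length at least $w_0$. Move some of them, of total length $w$ with $w_0\le w<w_0+D$, to the right end. Applied to $\1$, they give a fixed element of $C_2(A)+\g_{-1}A$. Its part in $C_2(A)$ is a combination of monomials of length less than $w$. In the other part, move the factor $J_{-1}$ to the left end and remove it by \eqref{ward}.

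By Lemma \ref{straight}, all the resulting terms have smaller size, and the counting principle applies. So, at the cost of a factor $n^{O(W)}$, we may assume that the factors $a_{-1}$ of each $u_b$ have total length less than $w_0$. Every other factor $a_{-j}$ has weight at least $\frac{D+1}D\wt a$. The total length is then at most $d=\frac D{D+1}W+pw_0$.

By Lemma \ref{words}, it remains to estimate $\phi$ on a word of weight at most $W$ and length at most $d$. Expand
$$a[(x-z_b)^{-j}]=\sum_{i\ge0}\binom{j+i-1}{j-1}z_b^i\,a_{-j-i}.$$
In weight $n$ the indices $i$ add up to at most $n$. We obtain monomials of length at most $d$, with total coefficient at most $(n+1)^W(1+K/r)^n$.
\qed

\begin{lemma}\label{low}
If $u_1,\dots,u_r$ are monomials of total weight at most $W\le n$, then
$$|\Phi(u;c)|\le n^{O(W+r)}\sup|\Phi(f_1e,\dots,f_re;c)|.$$
The supremum is over fields on $P$ of total weight at most $W$ which map the unit ball of $E(P)$ into the absolutely convex hull of the monomials.
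\end{lemma}
\pf The number $\Phi(u;c)$ is a sum of $n^{O(r)}$ terms $\Phi(\Pi_{h_1}u_1,\dots,\Pi_{h_r}u_r;c)$. If $h_b>h_*$, Lemma \ref{cat}(iv) gives
$$\Pi_{h_b}u_b=\sum_{j,\alpha}J^\alpha_{-j}\,\Pi_{h_b-j}\,Z^\alpha_{h_b,j}u_b .$$
Remove $J^\alpha_{-j}$ by \eqref{ward} and expand by Lemma \ref{straight}. We get terms of the same form, with smaller total weight and with total length increased by less than a constant $K_1$. Apply the counting principle, with size equal to length plus $K_1$ times weight. At the cost of a factor $n^{O(W)}$, we may assume that all $h_b\le h_*$. By Lemma \ref{cat}(iii), $\Pi_{h_b}u_b=f_be$ for a field $f_b$ of weight $\wt u_b-h_b$.

On $A_w$ the eigenvalues of $L_U(0)$ lie in $\frac1Q\Z\cap[0,w+h_*]$. With $h'$ running over these eigenvalues,
$$\Pi_h=1-\Big(1-\prod_{h'\ne h}\Big(\frac{L_U(0)-h'}{h-h'}\Big)^\nu\Big)^\nu .$$
This polynomial has degree $O(w+1)$. By \eqref{sug} and Lemma \ref{straight}, $f_be$ is thus a combination of monomials with total coefficient $n^{O(\wt u_b+1)}$. The same bound holds for $f_b$ on a basis of $E(P)$, since that basis is obtained from $e$ by fixed elements of $U(\hat\g)$. Rescaling the $f_b$ finishes the proof.
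\qed

\subsection{$C_2$-cofiniteness}

\begin{theorem}\label{c2}
Let $A$ be a simple vertex operator algebra of CFT type with $L(1)A_1=0$. Suppose that a simple Lie algebra $\g\subset A_1$ generates a quasi-lisse affine subalgebra $U$ of non-critical level, and that \eqref{fin} holds. Then $C(U,A)$ is simple, self-dual, of CFT type and $C_2$-cofinite.
\end{theorem}
\pf The first three properties were shown in Section 3. We must prove that $\phi=0$ when $n$ is large. Put $d_0=\lceil2Dn/r\rceil$. For large $n$ and all $d\ge d_0$,
\begin{equation}\label{contract}
\tfrac D{D+1}\big(d+n/r+O(r)\big)+O(r)\le d-1 .
\end{equation}

Let $W=d_0+n/r$. Apply in turn Lemma \ref{interpolate}, Lemma \ref{low} and Proposition \ref{cut}. The arguments occurring in $\mathsf M$ are combinations of monomials of total weight at most $W+O(r)$, with total coefficient $e^{O(r)}$. So Lemma \ref{reduce} and \eqref{contract} give
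$$\|\phi\|_{d_0}\le n^{O(n/r)}\exp(r^{O(1)})\,\theta^{\,n-W}\|\phi\|_{d_0}=e^{o(n)}\theta^{\,n}\|\phi\|_{d_0}.$$
Hence $\|\phi\|_{d_0}=0$ for all $n$ beyond a bound independent of $\phi$.

For $d_0<d\le n$, Lemmas \ref{interpolate} and \ref{reduce} and \eqref{contract} show that $\|\phi\|_{d-1}=0$ implies $\|\phi\|_d=0$. Thus $\|\phi\|_n=0$, which means that $\phi=0$.
\qed

\subsection{Rationality}
We need three results on tensor categories.

(T1) Let $V$ be a simple self-dual vertex operator algebra whose category of $C_1$-cofinite grading-restricted generalized modules is closed under contragredients. Then this category is rigid. If $V$ is $C_2$-cofinite and of CFT type, it is a finite braided tensor category containing all grading-restricted generalized modules \cite{M3}.

(T2) A simple algebra in a finite tensor category is exact \cite[Theorem 7.1]{CSZ}. In a fusion category it is therefore separable \cite{DMNO}. If the category is braided and the algebra is commutative, its modules form a finite tensor category \cite{SY}.

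(T3) Let $B$ be a commutative algebra in a finite braided tensor category $\cD$, with multiplication $\mu$ and a left inverse $\varepsilon$ of its unit. Suppose that $\varepsilon\mu$ is a nondegenerate pairing, and that $\mu$ composed with the corresponding coevaluation is a nonzero multiple of the unit. If the category of local $B$-modules is semisimple, then so is $\cD$ \cite[Section 3]{M1}.

If $U$ is simple, then $\cU$ is rigid by (T1) and has a projective unit. Hence $\cU$ is a fusion category. This way of obtaining semisimplicity from positivity of weights also appears in \cite[Section 3]{DJX}, and the result is announced in \cite{M3}.

\begin{theorem}\label{rat}
In Theorem \ref{c2}, suppose also that $U$ is simple and that every grading-restricted generalized $A$-module is completely reducible. Then $C(U,A)$ is rational.
\end{theorem}
\pf By Theorem \ref{c2} and (T1), the grading-restricted generalized $C$-modules form a finite braided tensor category $\mathcal C$. The Deligne product $\cD$ of $\cU$ and $\mathcal C$ is a vertex tensor category of $U\otimes C$-modules \cite{CKM2}. Write $A=\bigoplus_iM^i\otimes N^i$, with distinct irreducible $M^i\in\cU$ and $M^0\otimes N^0=U\otimes C$. Then $A$ is a simple commutative algebra in $\cD$, and its local modules are the $A$-modules in $\cD$ \cite{HKL,CKM1}.

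Let $\varepsilon$ be the projection onto $U\otimes C$. The radical of $\varepsilon\mu$ is a proper ideal, so it is zero. Consequently the induction functor $F:\cD\to\cD_A$ is both left and right adjoint to restriction. By (T2), it is a tensor functor between finite tensor categories.

For $N\in\mathcal C$, the isotypic component of $U$ in $F(N)$ is $U\otimes N$. By the two adjunctions, $F$ is fully faithful on $\mathcal C$, and every nonzero submodule of $F(N)$ meets this component. The coevaluation of $M^i$ gives an injection
$$U\otimes N^i\to(M^i\bt(M^i)^*)\otimes N^i\subset F((M^i)^*).$$
Its extension $F(N^i)\to F((M^i)^*)$ is therefore injective.

The subquotients of objects of $F(\cU)$ form a tensor subcategory. This subcategory is semisimple, because a surjective tensor functor preserves projective objects \cite[Theorem 2.5]{EO}. It contains all the $F(N^i)$. Since $F$ is exact and fully faithful on $\mathcal C$, the $N^i$ generate a fusion subcategory of $\mathcal C$.

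Thus $A$ lies in a fusion subcategory of $\cD$, and it is separable by (T2). The bimodule maps $A\to A\bt A$ form a space isomorphic to $\Hom(A,U\otimes C)=\C$, spanned by the coproduct attached to $\varepsilon\mu$. So the composite of $\mu$ with this coproduct is nonzero, and (T3) shows that $\cD$ is semisimple. Hence $\mathcal C$ is semisimple. Every finitely generated weak $C$-module lies in $\mathcal C$ \cite[Proposition 2.11]{M2}, so $C$ is rational.
\qed

\section{Rationality and $C_2$-cofiniteness of diagonal coset vertex operator algebras}

From now on $A=L_\g(k,0)\otimes L_\g(l,0)$ with $k,l\ne-h^\vee$, and $U=U_\g(k,l)$. We write $X_k$ for the associated variety of $L_\g(k,0)$.

\begin{theorem}\label{diagonal}
Let $l$ be a positive integer with $k+l\ne-h^\vee$, and suppose that $U_\g(k,l)$ is quasi-lisse. Then $C_\g(k,l)$ is simple, self-dual, of CFT type and $C_2$-cofinite. If $U_\g(k,l)$ is simple, then $C_\g(k,l)$ is also rational.
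\end{theorem}
\pf The quotient of $R_A=R_{L_\g(k,0)}\otimes R_{L_\g(l,0)}$ by the diagonal currents is a quotient of the finite dimensional algebra $R_{L_\g(l,0)}$. So \eqref{fin} holds, and Theorem \ref{c2} applies.

The composite $R_U\to R_A\to R_{L_\g(k,0)}$ is surjective, so $L_\g(k,0)$ is quasi-lisse. As noted before Theorem \ref{rat}, its grading-restricted generalized modules are then completely reducible. Since $L_\g(l,0)$ is regular \cite{DLM}, the same holds for $A$. If $U$ is simple, Theorem \ref{rat} applies.
\qed

\begin{theorem}\label{main}
Let $\g$ be any simple Lie algebra, $k$ an admissible number for $\hat\g$, and $l$ a positive integer. Then $C(L_\g(k+l,0),L_\g(k,0)\otimes L_\g(l,0))$ is rational and $C_2$-cofinite.
\end{theorem}
\pf By Theorem \ref{adm}(ii), $U=L_\g(k+l,0)$. The number $k+l$ is admissible, so $U$ is quasi-lisse by Theorem \ref{adm}(iii). Apply Theorem \ref{diagonal}.
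\qed

\vskip.2cm
In particular, the hypothesis of rationality and $C_2$-cofiniteness can be dropped from Lin's classification of irreducible modules \cite[Theorem 4.8]{Lin1}.

We turn to non-admissible levels. A nilpotent orbit is \emph{rigid} if it is not induced from a proper Levi subalgebra. The zero orbit is rigid, and so is the minimal orbit unless $\g$ is of type $A$.

\begin{theorem}\label{rigid}
If $X_k$ is a union of rigid nilpotent orbits, then $C_\g(k,l)$ is simple, self-dual and $C_2$-cofinite for every positive integer $l$.
\end{theorem}
\pf Here $k+h^\vee>0$, so it suffices to show that $U$ is quasi-lisse. Suppose that $x\in X_U$ is not nilpotent. The closure of the cone over the orbit of $x$ contains a nilpotent orbit of the same dimension as that of $x$, and this orbit is not rigid \cite{BK}. Let $f\in X_U$ belong to it.

The Drinfeld--Sokolov reduction $H_f$ is exact on the Kazhdan--Lusztig category, and a quotient $V$ of a vacuum module has $H_f(V)\ne0$ exactly when $f\in X_V$ \cite{Ar1}. Moreover $H_f(A)\cong H_f(L_\g(k,0))\otimes L_\g(l,0)$, because $L_\g(l,0)$ is integrable \cite{ACF}. From $0\ne H_f(U)\subset H_f(A)$ we conclude that $f\in X_k$, a contradiction.
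\qed

\section{Levels at which diagonal cosets are rational and $C_2$-cofinite}

In this section we prove converses to the results of Section 5.

\begin{proposition}\label{necessary}
Let $k,l\in\C\setminus\{0,-h^\vee\}$, and suppose that $C_\g(k,l)$ is $C_2$-cofinite. Then, after possibly interchanging $k$ and $l$, the level $l$ is a positive integer and $L_\g(k,0)$ is quasi-lisse.
\end{proposition}
\pf Let $\omega$ be the conformal vector of $A$, and let $J^\alpha$ be the diagonal currents. The vector $2(k+l+h^\vee)\omega-\sum_\alpha J^\alpha_{-1}J^\alpha_{-1}\1$ lies in $C_\g(k,l)$, so its class in $R_A$ is nilpotent. Thus
$$\frac{l}{k+h^\vee}(x,x)+\frac{k}{l+h^\vee}(y,y)-2(x,y)=0\qquad(x\in X_k,\ y\in X_l).$$
Both varieties are cones, so each of the three terms vanishes. The spans of $X_k$ and $X_l$ are then orthogonal ideals of $\g$, and we may assume $X_l=0$. By \cite{DM}, $l$ is a positive integer. Also, the conformal vector $\omega'$ of $V=L_\g(k,0)$ is nilpotent in $R_V$.

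Let $v\in V_d$ represent an invariant polynomial of degree $d>0$. Then $v_0V\subset C_2(V)$. The formula $[v_1,a_j]=(v_0a)_{j+1}+(v_1a)_j$ shows that $v_1$ preserves $C_2(V)$ and induces a derivation of $R_V$. Derivations preserve the nilradical, and $v_1\omega'=dv$ in $R_V$ by skew-symmetry. Hence all homogeneous invariants of positive degree vanish on $X_k$, so $X_k$ consists of nilpotent elements.
\qed

\begin{proposition}\label{log}
Let $l$ be a positive integer and $k+h^\vee>0$. If $k+l$ is admissible and $k$ is not, then $C_\g(k,l)$ is not rational.
\end{proposition}
\pf We regard $A$ as an object of category $\mathcal O$ for the diagonal $\hat\g$, graded by $L(0)$. The weights $k\Lambda_0$ and $(k+l)\Lambda_0+\lambda$, with $\lambda$ integral, all have the same integral Weyl group $\widehat W$.

We first show that $U$ is not simple. Let $\chi$ be the product of ${\rm ch}\,L_\g(k,0)$ and the Weyl--Kac denominator, normalized to have highest term $e^{k\Lambda_0+\hat\rho}$. If $U$ were simple, then $\chi\cdot{\rm ch}\,L_\g(l,0)$ would be $\widehat W$-anti-invariant, by Theorem \ref{adm}(iii) and the character formula for admissible modules \cite{KW}. Both factors are supported on weights $\mu$ of a fixed positive level with $(\mu,\mu)$ bounded above. Such series multiply without zero divisors, and $\widehat W$ acts on them compatibly with products. As ${\rm ch}\,L_\g(l,0)$ is invariant, $\chi$ would be anti-invariant. Then $k\Lambda_0+\hat\rho$ would be regular and dominant, contrary to our assumption.

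Hence the singular vector $v$ of Theorem \ref{adm}(i), at level $k+l$, is nonzero in $U$. If $w$ is its conformal weight, then $U_j=V_\g(k+l,0)_j$ for $j\le w$. Let $N$ be the summand containing $\1$ in the decomposition of $A$ by linkage classes \cite{DGK}. The invariant form of $A$ is nondegenerate on $N$.

The composition factors of $N$ have $\g$-dominant highest weights $y\circ(k+l)\Lambda_0$ with $y\in\widehat W$. Either $y=1$, which occurs once, or $y\ge s_0$ in the Bruhat order, in which case the factor starts in conformal weight at least $w$. Thus $N_j=U_j$ for $j<w$.

Put $\kappa=k+l+h^\vee$, so that $\Omega v=2\kappa wv$. Identify the vacuum modules of levels $k+l+\epsilon$ by the PBW theorem, and write $J^\alpha_jv=\epsilon\,\xi^\alpha_j+O(\epsilon^2)$ for $j\ge1$. By \eqref{sug},
$$\sum_{j\ge1,\alpha}J^\alpha_{-j}\xi^\alpha_j=wv .$$
Let $(\,,\,)_\epsilon$ be the invariant form at level $k+l+\epsilon$. Choose $v'\in N_w$ with $(v',x)=\frac{d}{d\epsilon}\big|_0(v,x)_\epsilon$ for all $x\in U_w$. After projecting, we may ass&#8203;ume $\Omega v'=2\kappa wv'$. Then $(J^\alpha_jv',x)=(\xi^\alpha_j,x)$ for all $x\in U_{w-j}=N_{w-j}$, so $J^\alpha_jv'=\xi^\alpha_j$. Now \eqref{sug} gives
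$$L_Cv'=-(w/\kappa)\,v\ne0,\qquad L_Cv=0 .$$
So $L_C$ is not semisimple on $A$, which is an admissible $C_\g(k,l)$-module. Hence $C_\g(k,l)$ is not rational.
\qed

\vskip.2cm
Let $\mathcal E_\g$ be the finite set consisting of the pairs $(p/q-h^\vee,l)$, where $p,q,l$ are positive integers with $p+lq<h_\g$, and of their transposes. It is empty for $\g=sl_2$.

\begin{theorem}\label{range}
Let $k,l\in\C\setminus\{0,-h^\vee\}$ and $(k,l)\notin\mathcal E_\g$. Then $C_\g(k,l)$ is rational and $C_2$-cofinite if and only if one of $k,l$ is a positive integer and the other is admissible.
\end{theorem}
\pf Sufficiency is Theorem \ref{main}. For necessity, Proposition \ref{necessary} allows us to assume that $l\in\Z_{>0}$ and that $k+h^\vee=p/q>0$ in lowest terms. Since $p+lq\ge h_\g\ge h^\vee$, the number $k+l$ is admissible. By Proposition \ref{log}, so is $k$.
\qed

\begin{corollary}\label{deligne}
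Let $\g$ be of type $D_4,E_6,E_7$ or $E_8$, and let $k$ be an integer with $-h^\vee/6-1\le k\le-1$. Then $C_\g(k,l)$ is simple, self-dual and $C_2$-cofinite for every positive integer $l$. It is not rational if $l\ge-k$.
\end{corollary}
\pf At these levels $X_k$ is the closure of the minimal nilpotent orbit \cite{AM}. Apply Theorem \ref{rigid} and Proposition \ref{log}.
\qed

\begin{remark}\label{open}
Two questions are not settled here. For a positive integer $l$, $C_2$-cofiniteness of $C_\g(k,l)$ requires $L_\g(k,0)$ to be quasi-lisse, but our proof of sufficiency needs $U_\g(k,l)$ to be quasi-lisse. We have verified the latter only in the situations of Theorems \ref{main} and \ref{rigid}. We have also not decided rationality for those finitely many pairs in $\mathcal E_\g$ for which $k+l$ is not admissible.
\end{remark}

\end{document}
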